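# Modular invariance of the dimension of the critical almost Mathieu spectrum, and Bellissard's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma_\alpha$ be the spectrum of the critical almost Mathieu operator with irrational frequency $\alpha$. We prove that $\dim_H\Sigma_\alpha$ is invariant under the action of $GL_2(\mathbb Z)$ on $\alpha$. It is therefore constant almost everywhere. Together with known bounds, this proves a conjecture of Bellissard. We also prove that $\dim_H\Sigma_\alpha>0$ for every quadratic irrational, including the golden mean.

## 1. Introduction

For irrational $\alpha$, consider on $\ell^2(\mathbb Z)$ the operator
$$(Hu)_n=u_{n+1}+u_{n-1}+2\cos 2\pi(x+n\alpha)\,u_n .$$
Its spectrum $\Sigma_\alpha\subset[-4,4]$ is a slice of the Hofstadter butterfly. Let $N_\alpha$ be the integrated density of states and $L_\alpha$ the Lyapunov exponent. All three depend only on $\pm\alpha \bmod 1$.

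Around 1995 Bellissard conjectured that there is $\kappa\in(0,\frac12]$ with $\dim_H\Sigma_\alpha=\kappa$ for almost every $\alpha$ (see the introduction of [QW]).

### Previous results

- Becker, Jitomirskaya and Krasovsky [BJK] proved that $\dim_H\Sigma_\alpha\le\frac12$ for every irrational $\alpha$.
- Avila, Last, Shamis and Zhou [ALSZ] proved that the dimension is $0$ when $\alpha$ is exponentially well approximated by rationals.
- Helffer, Liu, Qu and Zhou [HLQZ] proved that it is positive on a dense null set of frequencies.
- In November 2026, Qu and Wang [QW] proved that $\dim_H\Sigma_\alpha\ge d$ for almost every $\alpha$, with an absolute constant $d>0$. They leave almost sure constancy open.

Both positivity results require large partial quotients, so neither covers the golden mean.

### New results

For $Z\subset\mathbb R$ put
$$d_\alpha(Z)=\dim_H\{E\in\Sigma_\alpha: N_\alpha(E)\in Z+\mathbb Z\}.$$

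**Theorem A.** *For every irrational $\alpha>0$ and every $Z\subset\mathbb R$,*
$$d_\alpha(Z)=d_\alpha(Z+\alpha)=d_{1/\alpha}(Z/\alpha).\tag{1}$$
*Consequently:*

1. *$\dim_H\Sigma_{(a\alpha+b)/(c\alpha+d)}=\dim_H\Sigma_\alpha$ for every irrational $\alpha$ and all integers with $ad-bc=\pm1$.*
2. *$\dim_H(\Sigma_\alpha\cap U)=\dim_H\Sigma_\alpha$ for every open interval $U$ that meets $\Sigma_\alpha$.*
3. *There is a constant $\kappa$ such that $\dim_H\Sigma_\alpha=\kappa$ for almost every $\alpha$.*

The results of [QW] and [BJK] quoted above give $0<\kappa\le\frac12$, so **Bellissard's conjecture holds**. Theorem A itself uses neither result. We do not determine the value of $\kappa$.

For $k\ge1$, let $h_k(\alpha)$ be the maximum of $L_\alpha$ over the spectral gaps on which $N_\alpha\equiv\pm k\alpha \pmod 1$, or $0$ if there is no such gap. Put $h_0=\infty$.

**Theorem B.** *Let $\alpha>0$ be irrational.*

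1. *$h_1(\alpha)>h_2(\alpha)>h_3(\alpha)>\dots>0$.*
2. *There is $C=C(\alpha)$ such that for all integers $k,l\ge0$,*
$$h_k(\alpha)\le\alpha\,h_l(1/\alpha)\ \text{ if } l\le\alpha k-C,\qquad h_k(\alpha)\ge\alpha\,h_l(1/\alpha)\ \text{ if } l\ge\alpha k+C.$$

The positivity in part 1 says that all gaps are open. This is the critical Dry Ten Martini statement, which is not new; see [BF].

**Theorem C.** *Let $\alpha$ be a quadratic irrational. Then $h_k(\alpha)\asymp1/k$, the function $N_\alpha$ is Hölder continuous, and $\dim_H\Sigma_\alpha>0$. The gap with label $k$ has length at least $c|k|^{-B}$, for some $c,B>0$ depending on $\alpha$.*

### Method and credits

The key observation of Rains [Ra, §2], anticipated by Etingof [Et], is that a fundamental matrix of a difference equation with periodic coefficients also solves a second equation, with step and period exchanged. The second equation is the monodromy of the first. If the fundamental matrix has controlled singularities, the new equation lies in a small explicit family.

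We apply this idea to the eigenvalue equation of $H$, where the exchange is $\alpha\mapsto1/\alpha$. The monodromy belongs to a family $\mathcal X$ that is larger than the almost Mathieu family. A maximum principle on $\mathcal X$ brings us back to the almost Mathieu operator and gives Theorem B. The numbers $h_k$ determine $\Sigma_\alpha$ through a conformal map, and Theorem B is precise enough to compare dimensions.

Several ingredients have precedents.

- Buslaev and Fedotov [BuF] developed the same exchange for Harper's equation under the name *monodromization*, and showed that minimal entire solutions have trigonometric monodromy matrices. We prove the real, locally uniform version that we need.
- Approximate self-similarity was studied semiclassically by Helffer and Sjöstrand [HS].
- The idea of excluding critical points of the Lyapunov exponent inside a gap appears in Riedel's work [Ri], with energy and coupling as the variables.
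- Lemma 5.1 is a variant of a theorem of Hamilton [Ha].

## 2. Standard facts

Write $\mathbb T=\mathbb R/\mathbb Z$ and $z=e^{2\pi ix}$. A continuous map $A:\mathbb T\to SL_2(\mathbb R)$ defines a cocycle with exponent
$$L(\alpha,A)=\inf_n\frac1n\int_{\mathbb T}\log\|A(x+(n-1)\alpha)\cdots A(x)\|\,dx .$$
This is upper semicontinuous in $A$.

The cocycle is *uniformly hyperbolic* (UH) if it has continuous invariant line fields $u$ and $s$ that are uniformly expanded and contracted. Its *degree* is the common degree of $u,s:\mathbb T\to\mathbb{RP}^1$. Let $P(x)$ be the projection onto $u(x)$ along $s(x)$.

**(F1)** UH is an open condition, and the degree is locally constant. If $A$ is analytic, so is $P$. Near a UH cocycle the exponent is $C^1$, also under perturbations that change the determinant, and
$$dL_A(B)=\int_{\mathbb T}\operatorname{tr}(PA^{-1}B)\,dx .$$
See [Ru], [Av].

**(F2)** Let
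$$T_E(x)=\begin{pmatrix}E-2\cos2\pi x&-1\\1&0\end{pmatrix},$$
so that $L_\alpha(E)=L(\alpha,T_E)$. Then $T_E$ is UH exactly when $E\notin\Sigma_\alpha$. If its degree is $k$, then $N_\alpha(E)\equiv-k\alpha\pmod1$. The function $N_\alpha$ is continuous, $dN_\alpha$ has support $\Sigma_\alpha$, and $L_\alpha(E)=\int\log|E-t|\,dN_\alpha(t)$. See [DF].

**(F3)** For analytic $A$ and irrational $\alpha$, the function $y\mapsto L(\alpha,A(\cdot+iy))$ is even and convex, with right derivative in $2\pi\mathbb Z$. If it is positive and constant near $0$, then $A$ is UH [Av, Theorems 5 and 6].

**(F4)** $\Sigma_\alpha$ is a Cantor set, and $L_\alpha$ is continuous and vanishes on it (see [AJ]). The set $\Sigma_\alpha$ depends continuously on the irrational $\alpha$ in the Hausdorff metric [AMS].

By (F2), $h_k$ is the largest exponent of a UH cocycle $T_E$ of degree $\pm k$. By (F4), $h_k\to0$, and infinitely many $h_k$ are positive. The matrix $T_{-E}(x+\frac12)$ is conjugate to $-T_E(x)$ by $\operatorname{diag}(1,-1)$. Hence $L_\alpha$ has the same maximum on the gaps with labels $k$ and $-k$.

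## 3. A maximum principle

Fix an irrational $\alpha$ and write $L(A)=L(\alpha,A)$. Let $\mathcal X$ be the set of maps $A:\mathbb T\to SL_2(\mathbb R)$ of the form
$$A(x)=A_{-1}z^{-1}+A_0+A_1z,\qquad \operatorname{tr}A_{\pm1}=-1 .$$
It contains every $T_E$ and is invariant under constant real conjugation. Since $\det A\equiv1$, the matrices $A_{\pm1}$ have rank one.

**Lemma 3.1.** *If $A\in\mathcal X$ and $L(A)>0$, then $A$ is UH.*

*Proof.* Let $\ell(y)=L(A(\cdot+iy))$. As $y\to+\infty$, the matrix $zA$ tends uniformly to $A_{-1}$, which has spectral radius $1$. So $\ell(y)\le2\pi y+o(1)$. If $\ell'(0+)\ge2\pi$, convexity would give $\ell(0)\le0$. Hence $\ell'(0+)=0$. By (F3), $\ell$ is constant near $0$ and $A$ is UH. ∎

**Lemma 3.2.** *A UH cocycle $A\in\mathcal X$ of nonzero degree is not a local maximum of $L$ on $\mathcal X$.*

*Proof.* Suppose it is. In the space of real matrix trigonometric polynomials of degree at most one, $\mathcal X$ is defined by $\det A\equiv1$ and $\operatorname{tr}A_1=-1$. At a constrained maximum, the differentials of $L$ and of the constraints are linearly dependent.

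By (F1), there are therefore $\mu\in\mathbb R$, $\gamma\in\mathbb C$ and a real scalar trigonometric polynomial $f=\sum_{|n|\le2}f_nz^n$, not all zero, such that
$$\int_{\mathbb T}\operatorname{tr}\Big(\big[(\mu P+f)A^{-1}-\gamma z-\bar\gamma z^{-1}\big]B\Big)dx=0$$
for every $B$ of degree at most one. So the real analytic matrix function $W=(\mu P+f)A^{-1}$ has Fourier coefficients $W_0=0$ and $W_1=\gamma I$. Put $V=\sum_{n\ge1}W_nz^n$, so that $W=V+\overline V$.

Write $X^\sigma(x)=X(x+\alpha)$. Since $P^\sigma A=AP$,
$$(WA-f)^\sigma=AW-f.\tag{2}$$
The products $\overline VA$ and $A\overline V$ have no positive Fourier modes. The products $VA$ and $AV$ have no negative modes, and have the same constant term $\gamma A_{-1}$. Take the positive modes in (2) and add this constant. With $f_+=f_1z+f_2z^2$, we get
$$(VA-f_+)^\sigma=AV-f_+ .$$
Thus $\Xi=VA-f_+$ is continuous, has no negative modes, and satisfies $\Xi^\sigma A=A\Xi$.

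Decompose $\Xi$ with respect to $u\oplus s$. Its off-diagonal parts vanish, since otherwise they would grow exponentially in one time direction. Its diagonal entries are invariant under an irrational rotation, so they are constant. Hence $\Xi=a+bP$ with $a,b\in\mathbb C$.

If $b\ne0$, then $P$ is real and has no negative modes. It is then constant, and the degree is zero. So $b=0$, and
$$V=(a+f_1z+f_2z^2)A^{-1}.$$
The lowest coefficient of $A^{-1}$ is that of $z^{-1}$, and it has rank one. Comparing the coefficients of $z^{-1}$, $z^0$ and $z^1$ gives in turn $a=0$, $f_1=0$ and $f_2=\gamma=0$. So $V=0$ and $\mu P+f=0$. As $P$ has rank one, $\mu=0$ and $f=0$. This is a contradiction. ∎

### Normal forms

Let $R_\theta$ be rotation by $\theta$, and let $\Lambda(t)=\operatorname{diag}(\sqrt{1+t^2}+t,\ \sqrt{1+t^2}-t)$. For $v>0$ and $\phi\in\mathbb R$ put
$$A_{v,\phi}(x)=\Lambda(1/v)\,R_{\phi+\pi x}\,\Lambda(-v)\,R_{\phi-\pi x},\qquad c=\sqrt{1+v^2}.$$

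Identify $\mathbb R^2$ with $\mathbb C$. In the coordinates $(\zeta,\bar\zeta)$ a real matrix has the form $\begin{pmatrix}a&b\\\bar b&\bar a\end{pmatrix}$. For $A_{v,\phi}$, multiplication gives
$$a=\frac{c^2}{v}e^{2i\phi}-z^{-1},\qquad b=\frac cv e^{-2i\phi}-cz.\tag{3}$$
So $A_{v,\phi}\in\mathcal X$, and the kernel of its coefficient of $z$ is the first axis of these coordinates. That axis is a non-real line.

Let $\mathcal X^+$ consist of those $A\in\mathcal X$ for which $\ker A_1$ lies in the same component of $\mathbb{CP}^1\setminus\mathbb{RP}^1$ as that axis. It is open in $\mathcal X$. Conjugation by a reflection exchanges the two components.

**Lemma 3.3.** *Let $A\in\mathcal X$ be UH. If $\ker A_1$ is a real line, then $A$ is $GL_2(\mathbb R)$-conjugate to some $T_E$. If $A\in\mathcal X^+$, then $A$ is $SL_2(\mathbb R)$-conjugate to some $A_{v,\phi}$.*

*Proof.* Suppose a real vector $\mathbf e$ spans $\ker A_1$. It also spans $\ker A_{-1}$, so $A\mathbf e$ is constant. It is not a multiple of $\mathbf e$, since otherwise $\operatorname{tr}A$ would be constant. In the basis $(-A\mathbf e,\mathbf e)$, the second column of $A$ is $(0,0)^t-(1,0)^t$. The determinant and the trace then force $A=T_E$.

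If $A\in\mathcal X^+$, conjugate by $SL_2(\mathbb R)$ so that $\ker A_1$ is the first complex axis. Then $a=a_0-z^{-1}$ and $b=b_0+b_1z$. The identity $|a|^2-|b|^2=1$ gives
$$a_0=-b_1\bar b_0,\qquad |b_0|^2|b_1|^2=|b_0|^2+|b_1|^2 .$$
If $b_0b_1=0$, then $b=0$ and $A$ is a rotation, which is not UH. Otherwise $|b_1|=c$ and $|b_0|=c/v$ for some $v>0$. Conjugation by a rotation makes $b_1=-c$, which is (3). ∎

We need two more identities. First, let $B(x)=\begin{pmatrix}0&1\\1&0\end{pmatrix}\Lambda(-v)R_{\phi-\pi x}$. Then
$$B(x+\alpha)A_{v,\phi}(x)B(x)^{-1}=A_{1/v,\ \pi\alpha/2-\phi}(x+\alpha/2).\tag{4}$$
This transformation preserves UH and $L$. It replaces $v$ by $1/v$, and degree $n$ by degree $1-n$.

Second, conjugation by $\Lambda(1/v)^{-1/2}$ turns $A_{v,\phi}$ into
$$\widehat A=\begin{pmatrix}(c+1)(t-\cos2\pi x)&-r-v\sin2\pi x\\ r-v\sin2\pi x&(c-1)(t+\cos2\pi x)\end{pmatrix},\qquad t=\frac cv\cos2\phi,\quad r=c\sin2\phi.\tag{5}$$

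**Proposition 3.4.** *If $A\in\mathcal X$ is UH of degree $\pm k$ with $k\ge1$, then $L(A)\le\max(h_{k-1},h_k,h_{k+1})$.*

*Proof.* By Lemma 3.3 we may assume that $A\in\mathcal X^+$, with degree $n=\pm k$. Since $h_0=\infty$, we may also assume that $n\ne1$. Let $L_*>0$ be the supremum of $L$ over the UH members of $\mathcal X^+$ of degree $n$ or $1-n$. Both degrees are nonzero.

By Lemma 3.3 and (4), there is a maximizing sequence of matrices (5) with $0<v\le1$. For such $v$, all entries except the upper left one are bounded by an absolute constant. If $|t|$ is large, a fixed cone around the horizontal axis is invariant and expanded, and the degree is zero. Hence $t$ is bounded along our sequence.

Pass to a subsequence on which the parameters converge, with limit $A_*\in\mathcal X$. Upper semicontinuity gives $L(A_*)\ge L_*$, so $A_*$ is UH by Lemma 3.1. By (F1), $L(A_*)=L_*$ and $A_*$ has degree $n$ or $1-n$.

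If the limit of $v$ is positive, then $A_*\in\mathcal X^+$. It is then a local maximum of $L$ on $\mathcal X$, contrary to Lemma 3.2. So $v\to0$, and $r^2=c^2-v^2t^2\to1$. By (5), $A_*$ is conjugate to $T_{2t}$. Therefore $L_*\le\max(h_{|n|},h_{|1-n|})$. ∎

**Proof of Theorem B(1).** Suppose $h_k>0$. Choose $T_E$ of degree $\pm k$ with exponent $h_k$. By Lemma 3.2, some nearby $A\in\mathcal X$ has the same degree and a larger exponent. Proposition 3.4 gives
$$h_k<\max(h_{k-1},h_{k+1}).$$
If $h_k\ge h_{k-1}$, it follows inductively that $h_k<h_{k+1}<h_{k+2}<\cdots$. This contradicts $h_j\to0$. So $h_k>0$ implies $h_{k-1}>h_k$. Infinitely many $h_k$ are positive, and the claim follows. ∎

Proposition 3.4 now takes the form
$$L(\alpha,A)\le h_{k-1}(\alpha)\quad\text{for every UH } A\in\mathcal X\text{ of degree }\pm k,\ k\ge1.\tag{6}$$

## 4. Exchanging the step and the period

**Proposition 4.1.** *Let $\alpha>0$ be irrational and $E_0\in[-4,4]$. For real $E$ near $E_0$ there is a map $\Psi=\Psi_E:\mathbb R\to SL_2(\mathbb R)$, jointly continuous in $(x,E)$, such that*
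$$\Psi(x+\alpha)=\pm T_E(x)\Psi(x),\qquad \Psi(x+1)^{-1}=M(x/\alpha)\Psi(x)^{-1},$$
*where $M=M_E$ is a translate of a member of $\mathcal X$.*

*Proof.* Put $w=e^{2\pi ix/\alpha}$ and $w^{1/2}=e^{\pi ix/\alpha}$. At first we allow complex $E$ with $|E|<5$.

*Step 1: solutions for large $\operatorname{Im}x$.* For small $|z|$, the contraction principle solves
$$r_\pm(x)=\big(E-z-z^{-1}-r_\pm(x\pm\alpha)\big)^{-1},$$
with $r_\pm=-z+O(z^2)$ holomorphic in $(z,E)$. The vectors $(1,r_-(x-\alpha))^t$ and $(r_+(x),1)^t$ span $T_E$-invariant line fields. Take them as the columns of a matrix $G$, rescaling the second so that $\det G=1$. Then
$$T_E(x)G(x)=G(x+\alpha)\operatorname{diag}(\lambda,\lambda^{-1}),\qquad \lambda=\frac1{r_-}=-z^{-1}\exp\sum_{n\ge1}b_nz^n .$$

Let $m_n$ be the integer nearest to $n\alpha$, and put
$$\varphi(x)=\sum_{n\ge1}b_n\frac{z^n-w^{m_n}}{e^{2\pi in\alpha}-1}.$$
The denominator has modulus at least $4|n\alpha-m_n|$. For $\operatorname{Im}x>0$, the numerator has modulus at most
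$$2\pi\alpha^{-1}|x|\,|n\alpha-m_n|\,e^{-2\pi(n-1/(2\alpha))\operatorname{Im}x}.$$
So the series converges locally uniformly for large $\operatorname{Im}x$. It satisfies $\varphi(x+\alpha)-\varphi(x)=\sum b_nz^n$. Also, $\varphi(x+1)-\varphi(x)$ is a power series in $w$ without constant term.

Put $\chi(x)=\exp(-\pi ix^2/\alpha+\pi ix+\varphi(x))$. For $j=0,1$ define
$$F_j=G\operatorname{diag}(\chi w^{j/2},\ \chi^{-1}w^{-j/2}).$$
Then $\det F_j=1$, and
$$F_j(x+\alpha)=(-1)^{j+1}T_E(x)F_j(x),\qquad F_j(x+1)=F_j(x)\operatorname{diag}(\tau_j,\tau_j^{-1}).\tag{7}$$
Here $w\tau_j$ is a holomorphic function of $w$ near $0$, whose value at $0$ has modulus one.

*Step 2: two vector bundles.* The holomorphic solutions of
$$\psi(x+\alpha)=(-1)^{j+1}T_E(x)\psi(x)$$
are the sections of a rank two bundle on $\mathbb C/\alpha\mathbb Z=\{w\in\mathbb C^*\}$. Write $\psi^*(x;E)=\overline{\psi(\bar x;\bar E)}$. Extend the bundle to a bundle $\mathcal V_j$ on $\mathbb{CP}^1$, using the frame $F_j$ at $w=0$ and the frame $F_j^*$ at $w=\infty$.

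The bundle $\mathcal V_j$ depends holomorphically on $E$ and has trivial determinant. By the Birkhoff–Grothendieck theorem, $\mathcal V_j\cong\mathcal O(n_j)\oplus\mathcal O(-n_j)$ with $n_j\ge0$.

Now take $E=E_0$. If $n_j>0$, the subbundle $\mathcal L_j\cong\mathcal O(n_j)$ is unique, so it is preserved by $*$. The shift $S\psi=\psi(\cdot+1)$ preserves solutions and commutes with $*$. By (7), it lowers the order of vanishing at $0$ and at $\infty$ by at most one.

*Step 3: $n_j\le1$.* Suppose $n_j\ge2$. Choose a section $\psi$ of $\mathcal L_j$ that vanishes at both $0$ and $\infty$ and nowhere else. Then $\det(\psi,S\psi)$ is holomorphic on $\mathbb{CP}^1$ and vanishes at $0$. So it is identically zero.

The ratio $S\psi/\psi$ is rational in $w$ and has no zeros or poles in $\mathbb C^*$. Hence $S\psi=c_0w^m\psi$. Looking at a nonzero coordinate of $\psi$ in the frame $F_j$, we see from (7) that $m=\pm1$.

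The section $\psi^*$ of $\mathcal L_j$ is a monomial in $w$ times $\psi$. So $S\psi^*=c_1w^m\psi^*$. But applying $*$ to the equation for $\psi$ gives $S\psi^*=\bar c_0w^{-m}\psi^*$. This is a contradiction.

*Step 4: $n_0=0$ or $n_1=0$.* Otherwise $n_0=n_1=1$. Choose nonzero sections $\psi_0$ of $\mathcal L_0$ vanishing at $0$, and $\psi_1$ of $\mathcal L_1$ vanishing at $\infty$.

We have $F_1=F_0\operatorname{diag}(w^{1/2},w^{-1/2})$. So the entire $2\alpha$-periodic function $\det(\psi_0,\psi_1)$ is $O(|w|^{1/2})$ at $0$ and $O(|w|^{-1/2})$ at $\infty$. It therefore vanishes, and $w^{1/2}\psi_0$ is a meromorphic section of $\mathcal L_1$.

Changing the frame from $F_0$ to $F_1$ changes the order of $\psi_0$ at $0$ by $+\frac12$ if the fibre of $\mathcal L_0$ at $0$ is the second coordinate axis. Otherwise it changes the order by $-\frac12$. Since $\mathcal L_0$ is $*$-invariant, the change at $\infty$ is the same. The factor $w^{1/2}$ does not change the total order. So $n_1=n_0\pm1$, a contradiction.

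*Step 5: the monodromy.* Choose $j$ such that $\mathcal V_j$ is trivial at $E_0$, and choose a basis of global sections fixed by the antilinear involution $*$. Since $H^1(\mathbb{CP}^1,\mathcal O)=0$, Grauert's base change theorem extends these sections holomorphically to nearby $E$. Replace each extension $\psi$ by $(\psi+\psi^*)/2$.

The determinant of the two sections is nonzero and independent of $x$. After rescaling one of them, we obtain a fundamental matrix $\Psi$ of determinant one that is real for real $x$ and $E$.

The entire matrix function $\Psi(x+1)^{-1}\Psi(x)$ is $\alpha$-periodic. Call it $M(x/\alpha)$. Near $w=0$ we have $\Psi=F_jD(w)$ with $D$ holomorphic and invertible, so
$$M=D(e^{2\pi i/\alpha}w)^{-1}\operatorname{diag}(\tau_j^{-1},\tau_j)\,D(w).$$
Thus $M$ has a simple pole at $0$, and the trace of its residue has modulus one. For real $E$, reality gives the conjugate statement at $\infty$. So $M$ is a real trigonometric polynomial of degree one. A real translation makes $\operatorname{tr}M_{\pm1}=-1$. ∎

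**Lemma 4.2.** *There is $C_0=C_0(\alpha)$ with the following property. If $E\in[-4,4]$ and $(\alpha,T_E)$ is UH of degree $k$, then some $M\in\mathcal X$ is UH for the frequency $1/\alpha$, with*
$$L(1/\alpha,M)=L_\alpha(E)/\alpha,\qquad |\deg M-\alpha k|\le C_0 .$$

*Proof.* Cover $[-4,4]$ by finitely many compact intervals on which Proposition 4.1 applies. Translating $M$ changes neither its exponent nor its degree.

Let $\mathbf u(x)$, $x\in\mathbb R$, be a continuous unit vector spanning the unstable line of $T_E$. Put $g=\log\|T_E\mathbf u\|$, a continuous $1$-periodic function with mean $L_\alpha(E)$. The vector $\mathbf p=\Psi^{-1}\mathbf u$ satisfies
$$\mathbf p(x+\alpha)=\pm e^{-g(x)}\mathbf p(x),\qquad \mathbf p(x+1)=\pm M(x/\alpha)\mathbf p(x).$$
The first identity and unique ergodicity give
$$\log\|\mathbf p(x)\|=-xL_\alpha(E)/\alpha+o(x)\qquad(x\to+\infty).$$
So $y\mapsto\mathbb R\mathbf p(\alpha y)$ is a $1$-periodic invariant line field of $(1/\alpha,M)$, uniformly contracted at rate $L_\alpha(E)/\alpha$. In the same way, the stable line of $T_E$ gives a line field expanded at this rate. This proves UH and the formula for the exponent.

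Let $\theta(x)$ be a continuous angle of $\mathbf u(x)$. Since $\theta(x+1)=\theta(x)+\pi k$, the function $\theta(x+\alpha)-\theta(x)$ has mean $\pi k\alpha$. It takes this value at some $x_0\in[0,1]$. The change in the angle of $\mathbf p$ over $[x_0,x_0+\alpha]$ is $\pi\deg M$.

Write $\Psi(x)^{-1}=R_{\beta(x)}Q(x)$, with $\beta$ continuous and $Q$ positive definite. A positive definite matrix turns each vector by less than $\pi/2$. Hence
$$|\deg M-\alpha k|\le1+\pi^{-1}\operatorname{osc}_{[0,1+\alpha]}\beta .$$
By joint continuity and compactness, the right side is bounded independently of $E$. ∎

**Proof of Theorem B(2).** Apply Lemma 4.2 at an energy where $h_k(\alpha)$ is attained. Then apply (6) and Theorem B(1) at the frequency $1/\alpha$. This gives $h_k(\alpha)\le\alpha h_l(1/\alpha)$ for $0\le l\le\alpha k-C_0-1$. The same statement with $1/\alpha$ in place of $\alpha$ gives the other inequality. ∎

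## 5. Comparing comb domains

Let $I$ be a bounded open interval. Let $\eta:I\to[0,\infty)$ be such that $\{\eta>\varepsilon\}$ is finite for every $\varepsilon>0$. The *comb* with base $I$ and heights $\eta$ is
$$\Pi=\{\xi+iy:\ \xi\in I,\ y>\eta(\xi)\}.$$
It is simply connected, and its boundary in the sphere is locally connected. So a conformal map $\Theta$ from the upper half-plane $\mathbb H$ onto $\Pi$, with $\Theta(\infty)=\infty$, extends continuously to the boundary.

A point $\xi\in I$ with $\eta(\xi)=0$ is not a cut point of the boundary. It therefore has exactly one preimage $e(\xi)\in\mathbb R$ [Po, Chapter 2]. For $Z\subset\{\eta=0\}$ put
$$\dim_\Pi Z=\dim_He(Z).$$
This is unchanged if $\Pi$ and $Z$ are translated or dilated together.

For $a\in\mathbb R$, write $S(a,r)=\{a+\rho e^{i\theta}:0<\rho<r,\ \pi/4<\theta<3\pi/4\}$.

**Lemma 5.1.** *Let $\Omega\subset\mathbb H$ be open, let $\Phi:\Omega\to\mathbb H$ be holomorphic and injective, and let $X\subset\mathbb R$. Suppose that for each $a\in X$ there is $r>0$ such that:*

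- *$S(a,r)\subset\Omega$, and $\operatorname{Im}\Phi(\zeta)\ge r\operatorname{Im}\zeta$ on this sector;*
- *$\Phi(\zeta)$ tends to a real limit $\Phi(a)$ as $\zeta\to a$ in the sector.*

*Then $\dim_HX\le\dim_H\Phi(X)$.*

*Proof.* By countable stability of dimension, we may assume that $r$ is the same for all $a$. Replace $\Omega$ by the union of the sectors.

Let $s>\dim_H\Phi(X)$. Choose discs $D(c_j,r_j)$ with real centres and $\sum r_j^s<\infty$, such that each point of $\Phi(X)$ lies in infinitely many of them. Put $\varrho=\sup_jr_j^{-1}\mathbf 1_{D(c_j,2r_j)}$. With $dm$ denoting area,
$$\int_{\mathbb H}\varrho^2(\operatorname{Im}\zeta)^s\,dm\le C\sum r_j^s<\infty .$$
An arc tending to a point of $\Phi(X)$ has infinite $\varrho$-length, because each terminal subarc crosses one of the annuli $D(c_j,2r_j)\setminus D(c_j,r_j)$.

Put $\tilde\varrho=(\varrho\circ\Phi)|\Phi'|$. By injectivity and the lower bound on $\operatorname{Im}\Phi$, the measure $d\nu=\tilde\varrho^{\,2}(\operatorname{Im}\zeta)^s\,dm$ on $\Omega$ is finite.

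For $a\in X$, every radius of $S(a,r)$ has infinite $\tilde\varrho$-length near $a$. Integrate over the radii, and apply Cauchy–Schwarz on dyadic pieces of the sector. This gives
$$\sum_{n\ge0}\big(2^{ns}\,\nu(D(a,2^{-n}))\big)^{1/2}=\infty .$$
So for each $s'>s$ we have $\nu(D(a,2^{-n}))\ge2^{-ns'}$ for infinitely many $n$. The $5r$-covering lemma gives $\mathcal H^{s'}(X)<\infty$. ∎

**Proposition 5.2.** *Let $\Pi_1,\Pi_2$ be combs with heights $\eta_1,\eta_2$, whose bases contain an open interval $J$. Suppose that for all $K>1$ and $s>0$,*
$$\sum_{\xi\in J:\ \eta_1(\xi)>K\eta_2(\xi)}\eta_1(\xi)^s<\infty.\tag{8}$$
*If $Z\subset J$ and $\eta_1=\eta_2=0$ on $Z$, then $\dim_{\Pi_2}Z\le\dim_{\Pi_1}Z$.*

*Proof.* Fix $K>1$. Let $\Pi$ be the comb with heights $K\eta_2$, with maps $\Theta$ and $e$. Let $\Theta_1$ and $e_1$ be the maps for $\Pi_1$.

The vertical stretch $\Pi_2\to\Pi$ induces a $K$-quasiconformal self-map of $\mathbb H$ fixing $\infty$. By Mori's theorem, its inverse is locally $1/K$-Hölder on $\mathbb R$. Hence $\dim_{\Pi_2}Z\le K\dim_\Pi Z$. Since $K$ is arbitrary, it suffices to prove that $\dim_\Pi Z\le\dim_{\Pi_1}Z$.

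Put $\Omega=\Theta^{-1}(\Pi\cap\Pi_1)$ and $\Phi=\Theta_1^{-1}\circ\Theta$ on $\Omega$. For $\xi\in Z$, we have $\Phi(\zeta)\to e_1(\xi)$ as $\zeta\to e(\xi)$ in $\Omega$.

Let $\xi_j$ be the points that occur in (8), and put
$$\gamma_j=\Theta^{-1}\{\xi_j+iy:\ K\eta_2(\xi_j)<y\le\eta_1(\xi_j)\}.$$
Each of these segments has one end on $\partial\Pi$, and the $\gamma_j$ lie in a bounded set. Beurling's projection estimate (see [GM, Chapter III]) gives $\operatorname{diam}\gamma_j\le C\eta_1(\xi_j)^{1/2}$. So $\gamma_j$ lies in a disc $D(a_j,d_j)$ with real centre, where $\sum d_j^s<\infty$ for all $s>0$.

It follows that
$$X_0=\{a\in\mathbb R:\ |a-a_j|^2<d_j\text{ for infinitely many }j\}$$
has dimension zero. It remains to check the first hypothesis of Lemma 5.1 at each $a\in e(Z)\setminus X_0$. Translate so that $a=0$.

The point $0$ is not in the closure of any $\gamma_j$, because $\xi_j\notin Z$. Discard finitely many indices so that the others satisfy
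$$a_j^2\ge d_j,\qquad \sum d_j\le\tfrac1{16}.$$
Choose $r$ so small that the closed upper half-disc of radius $r$ misses the discarded arcs and is mapped into $J$ by $\operatorname{Re}\Theta$. In this half-disc, $\mathbb H\setminus\Omega$ is covered by the remaining $\gamma_j$.

Write $\zeta=x+iy$. If $|x|\le y$, then $|\zeta-a_j|^2\ge d_j/2>d_j^2$. So the set $\{|x|\le y,\ 0<|\zeta|\le r\}$ lies in $\Omega$. Consider the harmonic function on $\mathbb H$
$$b(\zeta)=y\Big(1+\frac{y^2-3x^2}{r^2}\Big)-2\sum_j\frac{d_j^2\,y}{|\zeta-a_j|^2}.$$

In the half-disc, its first term is at most $2y$. So $b\le0$ on the arcs $\gamma_j$ there, and $\limsup b\le0$ at real points. On the circle $|\zeta|=r$ the first term equals $2y(y^2-x^2)/r^2$, so $b\le0$ where $|x|\ge y$. The rest of the semicircle lies in a compact subset of $\Omega$, on which $\operatorname{Im}\Phi$ has a positive minimum.

By the maximum principle, $\operatorname{Im}\Phi\ge c_0b$ on $\Omega\cap D(0,r)$ for some $c_0>0$. On $S(0,r/2)$,
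$$b\ge\tfrac34y-4y\sum d_j\ge\tfrac12y .$$
Lemma 5.1 now gives $\dim_H(e(Z)\setminus X_0)\le\dim_He_1(Z)$. ∎

## 6. Proof of Theorem A

Define $\eta_\alpha(k\alpha+l)=h_{|k|}(\alpha)/\pi$ for $k,l\in\mathbb Z$, and put $\eta_\alpha=0$ elsewhere. This function is $1$-periodic and is infinite exactly on $\mathbb Z$.

By (F2) and (F4), $L_\alpha$ is the Green function of the complement of $\Sigma_\alpha$. The classical comb representation [EY] says that
$$\Theta_\alpha(E)=1+\frac i\pi\int\log(E-t)\,dN_\alpha(t)$$
maps $\mathbb H$ conformally onto the comb $\Pi_\alpha$ with base $(0,1)$ and heights $\eta_\alpha$. On the real line, $\Theta_\alpha=N_\alpha+iL_\alpha/\pi$. Hence
$$d_\alpha(Z)=\dim_{\Pi_\alpha}Z\qquad\text{for } Z\subset(0,1)\setminus(\mathbb Z+\alpha\mathbb Z).$$

**Proof of (1).** Each value of $N_\alpha$ is taken at no more than two points of $\Sigma_\alpha$, and likewise for $1/\alpha$. So we may remove $\mathbb Z+\alpha\mathbb Z$ from $Z$. By countable stability, we may also assume that $Z$ lies in an open interval $J$ on which the three functions
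$$\eta_\alpha(\xi),\qquad \eta_\alpha(\xi+\alpha),\qquad \alpha\,\eta_{1/\alpha}(\xi/\alpha)$$
are finite.

Each function defines a comb over the largest interval containing $J$ on which it is finite. These combs are translates of $\Pi_\alpha$, $\Pi_\alpha$ and $\alpha\Pi_{1/\alpha}$. The dimensions they assign to $Z$ are the three numbers in (1).

At a point $\xi=k\alpha+l\in J$, the three heights multiplied by $\pi$ are
$$h_{|k|}(\alpha),\qquad h_{|k+1|}(\alpha),\qquad \alpha\,h_{|l|}(1/\alpha).$$
Each $k$ occurs at most once, and $\big||l|-\alpha|k|\big|\le|\xi|$ is bounded on $J$. By Theorem B there is an integer $m\ge1$ such that, for $|k|>m$, all three numbers lie in
$$[\,h_{|k|+m}(\alpha),\ h_{|k|-m}(\alpha)\,].$$

Fix $K>1$. If one of the three heights exceeds $K$ times another, and $n=|k|>m$, then $h_{n-m}>Kh_{n+m}$. If $n<n'$ are two such integers in the same class modulo $2m$, then
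$$h_{n'-m}\le h_{n+m}<h_{n-m}/K .$$
So the numbers $h_{n-m}$, for these $n$, split into at most $2m$ geometrically decreasing sequences. Thus (8) holds for every ordered pair of our three combs. Proposition 5.2 proves (1).

**Part 1.** Take $Z=\mathbb R$ in (1). The maps $\alpha\mapsto\alpha+1$, $\alpha\mapsto-\alpha$ and $\alpha\mapsto1/\alpha$ generate the action of $GL_2(\mathbb Z)$. The first two do not change $\Sigma_\alpha$.

**Part 2.** Since $dN_\alpha$ has support $\Sigma_\alpha$, there is a nonempty open interval $Z\subset(0,1)$ with $N_\alpha^{-1}(Z)\subset U$. Finitely many of the sets $Z+n\alpha$ cover $\mathbb T$. By (1), $d_\alpha(Z)=\dim_H\Sigma_\alpha$.

**Part 3.** For fixed $s,\varepsilon>0$, the compact sets of $s$-dimensional Hausdorff content less than $\varepsilon$ form an open set in the Hausdorff metric. With (F4), this shows that $\alpha\mapsto\dim_H\Sigma_\alpha$ is Borel. By part 1, it is invariant under the Gauss map $\alpha\mapsto\{1/\alpha\}$. The Gauss map is ergodic for a measure equivalent to Lebesgue measure. So the function is constant almost everywhere. ∎

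## 7. Proof of Theorem C

Put $h^\alpha(s)=h_{\lfloor s\rfloor}(\alpha)$ for $s\ge1$, and $h^\alpha(s)=\infty$ for $s<1$. For $\alpha\in(0,1)$, $\beta=\{1/\alpha\}$ and $t=\alpha$, Theorem B gives a constant $C$ such that
$$t\,h^\beta(ts+C)\le h^\alpha(s)\le t\,h^\beta(ts-C)\qquad(s\in\mathbb R).\tag{9}$$
Relations of this form can be composed, and the factors $t$ multiply.

If the continued fraction of $\alpha$ is purely periodic, we obtain (9) with $\beta=\alpha$ and some $t<1$. Iteration gives (9) with $t^n$ in place of $t$, and with the fixed constant $C'=C/(1-t)$. For large $s$, choose $n$ such that $C'+1\le t^ns<(C'+1)/t$. Every $h_k$ with $k\ge1$ is positive and finite, so $h^\alpha(s)\asymp1/s$.

Every quadratic irrational is eventually periodic. Finitely many further uses of (9) give $h_k(\alpha)\asymp1/k$ in general.

Next we estimate the hyperbolic metric of $\Pi_\alpha$. Its density is at most $2/\delta$, where $\delta$ is the distance to the boundary. Fix $y_0>0$ and let $0<y\le y_0$. Call a slit or side wall *tall* if its height is at least $y/2$. Tall slits have labels $|k|\le C/y$. Since $\alpha$ is badly approximable, their abscissas are $cy$-separated, for a constant $0<c\le\frac12$.

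Start at a point of height $y$ with boundary distance $\delta_0$, and make two moves.

1. Move horizontally away from the nearest tall abscissa until the horizontal distance from it is at least $cy/4$. After a displacement $\rho$, the boundary distance is at least $\max(\delta_0-\rho,\rho)$. So this move has hyperbolic length $O(1+\log(y/\delta_0))$.
2. Move vertically to height $2y$. The boundary distance stays at least $cy/4$, so this move has length $O(1)$.

Repeat until the height exceeds $y_0$. Every later round has length $O(1)$, and the path ends in a fixed compact subset of $\Pi_\alpha$. So the starting point is at hyperbolic distance $O(1+\log(1/\delta_0))$ from $\Theta_\alpha(i)$.

In $\mathbb H$, the distance from $i$ to $\zeta$ is at least $\log(1/\operatorname{Im}\zeta)$. Hence, on any bounded set, $\delta(\Theta_\alpha(\zeta))\le C(\operatorname{Im}\zeta)^\gamma$ for some $\gamma\in(0,1)$. Koebe's theorem gives $|\Theta_\alpha'(\zeta)|\le C(\operatorname{Im}\zeta)^{\gamma-1}$. It follows that $\Theta_\alpha$, and so both $N_\alpha$ and $L_\alpha$, are $\gamma$-Hölder on $[-4,4]$.

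The mass distribution principle gives $\dim_H\Sigma_\alpha\ge\gamma$. Finally, $L_\alpha$ vanishes at the ends of the gap $G_k$ with label $k$. So $c/|k|\le h_{|k|}\le C|G_k|^\gamma$, which is the stated bound on gap lengths. ∎
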